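# Superstability implies symmetry, and a negative answer to Grossberg's existence question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that every $\mu$-superstable abstract elementary class has $\mu$-symmetry, and hence has unique limit models of cardinality $\mu$. We assume no tameness, no categoricity, and nothing about larger models. The proof also covers strictly stable classes in which splitting is continuous, and shows that the symmetry axiom of Shelah's good frames follows from the other axioms. Continuity is automatic for $\mu=\aleph_0$ and cannot be dropped for any uncountable $\mu$. Finally, we construct an abstract elementary class that is categorical in $\aleph_0$ and $\aleph_1$ and has no model of cardinality $\aleph_2$.

## 1. Introduction

### 1.1. Definitions

Let $K$ be an abstract elementary class (AEC) with strong substructure relation $\le$, and let $\mu\ge \mathrm{LS}(K)$. Types are Galois types, and $S(M)$ is the set of $1$-types over $M$. We call a model *small* if it has cardinality $\mu$. Our basic hypothesis concerns small models only.

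> $(H_\mu)$: $K_\mu$ is nonempty, has amalgamation, joint embedding and no maximal models, and $|S(M)|\le\mu$ for every small $M$.

A *universal chain* is an increasing continuous chain of small models in which each $M_{i+1}$ is universal over $M_i$. If $(M_i)_{i\le\delta}$ is a universal chain and $\delta<\mu^+$ is a limit ordinal, then $M_\delta$ is a *$(\mu,\delta)$-limit model over $M_0$*. By back-and-forth, two limit models over $M_0$ whose lengths have the same cofinality are isomorphic over $M_0$. *Uniqueness of limit models* says that this holds for all lengths.

For small $M\le N$, a type $p\in S(N)$ *splits* over $M$ if there are $A,B$ with $M\le A,B\le N$ and an isomorphism $h:A\to B$ over $M$ such that $h(p|A)\ne p|B$.

**Definition 1.1.** Assume $(H_\mu)$.

1. $K$ has *local character* at a regular $\theta\le\mu$ if, for every universal chain $(M_i)_{i\le\theta}$ and $p\in S(M_\theta)$, there is $i<\theta$ such that $p$ does not split over $M_i$. It is *$\mu$-superstable* if this holds at every regular $\theta\le\mu$.
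2. Splitting is *continuous* if the following holds for every universal chain $(M_i)_{i\le\delta}$ of limit length and $p\in S(M_\delta)$: if no $p|M_i$ with $i<\delta$ splits over $M_0$, then $p$ does not split over $M_0$.
3. ([Van16]) $K$ has *$\mu$-symmetry* if the following holds inside the saturated model of cardinality $\mu^+$. Let $M_0$ be a limit model over $N$, let $M$ be universal over $M_0$, and let $a\in M\setminus M_0$ and $b\notin M$. Suppose that $\mathrm{tp}(a/M_0)$ does not split over $N$ and $\mathrm{tp}(b/M)$ does not split over $M_0$. Then there is a limit model $M^b$ over $M_0$, containing $b$, such that $\mathrm{tp}(a/M^b)$ does not split over $N$.
4. $K$ has an *order of length $\mu^+$* if there are $N\in K_{\mu^+}$, a small $M\le N$, and elements $a_\alpha,b_\alpha\in N$ such that
$$\mathrm{tp}(a_\alpha b_\beta/M)\ne \mathrm{tp}(a_\gamma b_\beta/M)\qquad\text{whenever }\alpha<\beta<\gamma<\mu^+.$$

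### 1.2. Previous results

The papers [ShVi], [Van06], [GVV] and [Van16] aim to derive uniqueness of limit models from superstability. VanDieren [Van16] proved it under the additional hypothesis of $\mu$-symmetry. Boney and VanDieren extended her theorem to strictly stable classes. We use their results in the following form.

**Fact 1.2** ([Van16] for $\kappa=\aleph_0$; [BV, Theorem 1.2]). *Assume $(H_\mu)$, continuity of splitting and $\mu$-symmetry. Let $\kappa\le\mu$ be regular, and assume local character at every regular $\theta\in[\kappa,\mu]$. Then any two limit models over a small $M$ whose lengths have cofinality at least $\kappa$ are isomorphic over $M$.*

For the formulation with amalgamation only in $K_\mu$, see [Vas19a, Fact 2.7], [BV, §2] and [Bea].

Symmetry has been derived only from further assumptions. These include:

- saturation of unions of chains of saturated models of cardinality $\mu^+$ [Van16];
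- tameness, or failure of an order property [VV];
- categoricity above $\mu$, in classes with amalgamation and no maximal models [Vas17].

Whether superstability alone implies symmetry is asked in [Vas19b, Question 7.5(1)]. In [Vas19a, §2], whether symmetry is needed for uniqueness of limit models is called "a major open question". The most recent uniqueness theorems, [BM] and [Bea], still assume a form of it, namely nonforking amalgamation.

A related test problem is Grossberg's existence question [Sh01, Problem (5), p. 34]. If $K$ is categorical in $\lambda\ge\mathrm{LS}(K)$ and in $\lambda^+$, must it have a model of cardinality $\lambda^{++}$? Shelah proved that it must when $\lambda=\aleph_0$ and $K$ is a $\mathrm{PC}_{\aleph_0}$ class [Sh09, I.3.11]. Mazari-Armida, Vasey and Yang [MVY] rank the question with the categoricity conjecture as one of the two most important test problems for AECs. They prove that $(H_\mu)$ and continuity of splitting give a model of cardinality $\mu^{++}$. Other partial answers are surveyed in [MY].

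### 1.3. New results

**Theorem A.** *Assume $(H_\mu)$ and that splitting is continuous. Then $K$ has no order of length $\mu^+$, and $K$ has $\mu$-symmetry. In particular, every $\mu$-superstable AEC has $\mu$-symmetry.*

Together with Fact 1.2 this gives the theorem sought in the papers above.

**Corollary B.** *Every $\mu$-superstable AEC has uniqueness of limit models in $\mu$. More generally, Fact 1.2 holds without the hypothesis of symmetry.*

**Theorem C.** *The symmetry axiom for good $\mu$-frames follows from the other axioms. The frame need not be type-full.*

**Theorem D.**

1. *$(H_{\aleph_0})$ implies $\aleph_0$-superstability.*
2. *For every uncountable $\mu$ there is an AEC satisfying $(H_\mu)$ in which limit models with lengths of different cofinalities are never isomorphic. It has an order of length $\mu^+$, and it has local character at every regular $\theta\le\mu$ other than $\aleph_1$. It is categorical in $\mu^+$ and has no larger model.*

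By (1) and [MVY], $(H_{\aleph_0})$ alone gives a model of cardinality $\aleph_2$. This was known under locality assumptions on types [ShVa], [MY]. By (2), continuity cannot be omitted from Theorem A, Corollary B or the theorem of [MVY]. Taking $\mu=\aleph_3$ refutes [BV, Conjecture 1.1] and gives a negative answer to [Vas19b, Question 7.5(2)] as stated there.

**Theorem E.** *There is an AEC with Löwenheim–Skolem number $\aleph_0$, in a vocabulary with one ternary relation, that has amalgamation, is categorical in $\aleph_0$ and in $\aleph_1$, and has no model of cardinality $\aleph_2$.*

So Grossberg's question has a negative answer in ZFC.

The idea behind Theorem A is as follows. A failure of symmetry gives an order of length $\mu^+$. The usual route from an order to instability needs a much longer order, and hence hypotheses on larger models. We keep the order fixed and adjoin $\mu$ new elements beyond its end, one after another. Each is an accumulation point of the $a_\alpha$ over the entire model built so far, and each makes the types of all late $b_\beta$ split once more. Since $\mu^+$ is regular, some $b_\beta$ is late enough for all $\mu$ steps, and this contradicts stability. The examples in Theorems D(2) and E are built around orders beyond whose end nothing can be adjoined.

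## 2. Preliminaries

The material in this section is standard. We assume $(H_\mu)$ in Sections 2 and 3.

A *resolution* of $N\in K_{\mu^+}$ is an increasing continuous chain $(N_\alpha)_{\alpha<\mu^+}$ of small models with union $N$. Call $\mathfrak C\in K_{\mu^+}$ *saturated* if, for every small $M\le\mathfrak C$, every small extension of $M$ embeds into $\mathfrak C$ over $M$. We use the following facts (see [Sh09, §II.1]).

- Every small model has a universal extension. The saturated models are the unions of universal chains of length $\mu^+$.
- Every model of cardinality $\mu$ or $\mu^+$ has a saturated extension.
- Every isomorphism between small strong submodels of a saturated $\mathfrak C$ extends to an automorphism. Types over a small $M\le\mathfrak C$ correspond to orbits of $\mathrm{Aut}(\mathfrak C/M)$.

We write $\bar a\equiv_M\bar b$ for equality of types over a small $M$. This relation does not change when the ambient model is enlarged. Nonsplitting is monotone: if $M\le M'\le N'\le N$ and $p\in S(N)$ does not split over $M$, then $p|N'$ does not split over $M'$.

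A *global type* on a saturated $\mathfrak C$ is a family $\mathbf p$ of types $\mathbf p|M\in S(M)$, one for each small $M\le\mathfrak C$, that is compatible with restriction. It need not be realized in any extension of $\mathfrak C$. It is *$M_0$-invariant* if $g(\mathbf p|M)=\mathbf p|gM$ for all $M$ and all $g\in\mathrm{Aut}(\mathfrak C/M_0)$. In that case $\mathbf p|M$ does not split over $M_0$ whenever $M_0\le M$.

**Lemma 2.1** (cf. [Van06, I.4.10, I.4.12]). *Let $M_1\le\mathfrak C$ be universal over $M_0$, and suppose $p\in S(M_1)$ does not split over $M_0$. Then $p$ extends to a unique $M_0$-invariant global type $\mathbf p$. If $M_1\le M\le\mathfrak C$ and $q\in S(M)$ extends $p$ and does not split over $M_0$, then $q=\mathbf p|M$.*

*Proof.* For $M\ge M_0$, choose an embedding $f:M\to M_1$ over $M_0$ and put $\mathbf p|M=f^{-1}(p|fM)$. Since $p$ does not split over $M_0$, this is independent of $f$. Compatibility and invariance follow. For other $M$, define $\mathbf p|M$ by restriction. Invariance forces this formula, so $\mathbf p$ is unique. For $q$ as in the statement, $f(q)=q|fM=p|fM$. ∎

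**Lemma 2.2.** *If $K$ is $\mu$-superstable, then splitting is continuous.*

*Proof.* Let $(M_i)_{i\le\delta}$ and $p$ satisfy the hypothesis in Definition 1.1(2), and let $\mathbf p$ be the $M_0$-invariant extension of $p|M_1$. By Lemma 2.1, $p|M_i=\mathbf p|M_i$ for all $i<\delta$. Local character, applied to a cofinal subchain, gives $j<\delta$ such that $p$ does not split over $M_j$. As $\mathbf p$ is also $M_j$-invariant, Lemma 2.1 for $M_j\le M_{j+1}$ gives $p=\mathbf p|M_\delta$. ∎

The next lemma is Shelah's tree argument [Sh99, Claim 3.3]. The chain in it need not be universal.

**Lemma 2.3.** *There are no increasing continuous chain $(M_i)_{i\le\mu}$ of small models and $p\in S(M_\mu)$ such that $p|M_{i+1}$ splits over $M_i$ for all $i<\mu$.*

*Proof.* Suppose there are, with $M_\mu\le\mathfrak C$. Choose $A_i,B_i\le M_{i+1}$ and $h_i\in\mathrm{Aut}(\mathfrak C/M_i)$ with $h_iA_i=B_i$ and $h_i(p|A_i)\ne p|B_i$. Let $\kappa\le\mu$ be least with $2^\kappa>\mu$, so that $2^{<\kappa}\le\mu$.

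We define embeddings $f_\eta:M_i\to\mathfrak C$ for $\eta\in{}^i2$ and $i\le\kappa$. Start with the identity and take unions at limits. Given $f_\eta$, extend it to an automorphism $g$, and put $f_{\eta0}=g|M_{i+1}$ and $f_{\eta1}=gh_i|M_{i+1}$. Then $f_{\eta0}(p|B_i)$ and $f_{\eta1}(p|A_i)$ are distinct types over $gB_i$.

Some small $M^*\le\mathfrak C$ contains the ranges of all $f_\eta$ with $\eta\in{}^{<\kappa}2$. By continuity it also contains those with $\eta\in{}^\kappa2$. Extending the types $f_\eta(p|M_\kappa)$ to $M^*$ gives $2^\kappa>\mu$ distinct types, contrary to $(H_\mu)$. ∎

## 3. Proof of Theorem A

**Definition 3.1.** Let $(a_\alpha)_{\alpha<\mu^+}$ be a sequence in a saturated $\mathfrak C$. An element $c$ of an extension of $\mathfrak C$ is an *accumulation point of the sequence over $\mathfrak C$* if, for every small $M\le\mathfrak C$, we have $c\equiv_M a_\alpha$ for unboundedly many $\alpha$. We say that $K$ has the *accumulation property* if every such sequence in every saturated model has an accumulation point.

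### 3.1. Accumulation points exclude orders

**Proposition 3.2.** *If $K$ has the accumulation property, then it has no order of length $\mu^+$.*

*Proof.* Suppose $M\le N$ and $(a_\alpha,b_\alpha)_{\alpha<\mu^+}$ form such an order. We construct

- an increasing chain $(\mathfrak C_i)_{i\le\mu}$ of saturated extensions of $N$,
- an increasing continuous chain of small models $M_i\le\mathfrak C_i$ with $M_0=M$, and
- ordinals $\alpha_i<\mu^+$ for $i<\mu$,

such that
$$\mathrm{tp}(b_\beta/M_{i+1})\text{ splits over }M_i\quad\text{for every }\beta>\alpha_i.\tag{1}$$

Let $\mathfrak C_0$ be any saturated extension of $N$. At a limit $i$, let $M_i=\bigcup_{j<i}M_j$ and let $\mathfrak C_i$ be a saturated extension of $\bigcup_{j<i}\mathfrak C_j$.

Given $\mathfrak C_i$ and $M_i$, take a saturated $\mathfrak C_{i+1}\ge\mathfrak C_i$ containing an accumulation point $c$ of $(a_\alpha)$ over $\mathfrak C_i$. Choose $\alpha_i$ with $a_{\alpha_i}\equiv_{M_i}c$, and choose $h\in\mathrm{Aut}(\mathfrak C_{i+1}/M_i)$ with $h(a_{\alpha_i})=c$. Take small $A,M_{i+1}\le\mathfrak C_{i+1}$ with
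$$M_i\cup\{a_{\alpha_i}\}\subseteq A,\qquad A\cup hA\subseteq M_{i+1}.$$

To prove (1), fix $\beta>\alpha_i$. Apply the definition of accumulation point to a small strong submodel of $\mathfrak C_i$ containing $M\cup\{b_\beta\}$. This gives $\gamma>\beta$ with $c\,b_\beta\equiv_M a_\gamma b_\beta$. Suppose $\mathrm{tp}(b_\beta/M_{i+1})$ does not split over $M_i$. Then $h(b_\beta)\equiv_{hA}b_\beta$. Since $M\cup\{c\}\subseteq hA$, we obtain
$$a_{\alpha_i}b_\beta\ \equiv_M\ c\,h(b_\beta)\ \equiv_M\ c\,b_\beta\ \equiv_M\ a_\gamma b_\beta .$$
This is impossible because $\alpha_i<\beta<\gamma$. So (1) holds.

Finally, choose $\beta<\mu^+$ above all the $\alpha_i$. By (1), $\mathrm{tp}(b_\beta/M_\mu)$ contradicts Lemma 2.3. ∎

### 3.2. Continuity gives accumulation points

The next lemma is the usual direct limit construction, used in [MVY] to build models of cardinality $\mu^{++}$.

**Lemma 3.3.** *Let $\mathbf p$ be a global type on a saturated $\mathfrak C$, and let $(N_\alpha)$ be a resolution of $\mathfrak C$. Suppose that, for each limit $\delta<\mu^+$, the only type over $N_\delta$ extending all $\mathbf p|N_\alpha$ with $\alpha<\delta$ is $\mathbf p|N_\delta$. Then some saturated extension of $\mathfrak C$ contains an element that realizes $\mathbf p|M$ for every small $M\le\mathfrak C$.*

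*Proof.* Fix $d\in\mathfrak C$ realizing $\mathbf p|N_0$. We build an increasing continuous sequence of embeddings $f_\alpha:N_\alpha\to\mathfrak C$ such that $d$ realizes $f_\alpha(\mathbf p|N_\alpha)$. Let $f_0$ be the identity.

Given $f_\alpha$, extend it to an automorphism $g$, and let $e$ realize $\mathbf p|N_{\alpha+1}$. Then $g(e)\equiv_{f_\alpha N_\alpha}d$. Choose $h\in\mathrm{Aut}(\mathfrak C/f_\alpha N_\alpha)$ with $hg(e)=d$, and put $f_{\alpha+1}=hg|N_{\alpha+1}$. At a limit $\delta$, the type $f_\delta^{-1}(\mathrm{tp}(d/f_\delta N_\delta))$ extends every earlier $\mathbf p|N_\alpha$, so it equals $\mathbf p|N_\delta$.

The union $f$ embeds $\mathfrak C$ into itself. Extend $f$ to an isomorphism $F:\mathfrak C'\to\mathfrak C$ with $\mathfrak C\le\mathfrak C'$. Then $F^{-1}(d)$ is as required. ∎

**Proposition 3.4.** *If splitting is continuous, then $K$ has the accumulation property.*

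*Proof.* Let $(a_\alpha)_{\alpha<\mu^+}$ be a sequence in a saturated $\mathfrak C$. Fix a resolution $(N_\alpha)$ of $\mathfrak C$ that is a universal chain.

For $a\in\mathfrak C$, define an increasing continuous sequence of ordinals as follows. Put $\gamma_0=0$. Let $\gamma_{j+1}$ be the least $\gamma>\gamma_j$ such that $\mathrm{tp}(a/N_\gamma)$ splits over $N_{\gamma_j}$, and stop if there is none. By Lemma 2.3 the recursion stops at some $j<\mu$. So the set $D(a)$ of these ordinals is closed and has cardinality less than $\mu$.

We may pass to a subsequence of length $\mu^+$. So we may assume that there is an infinite regular $\theta\le\mu$ with $|D(a_\alpha)|<\theta$ for all $\alpha$. If $\delta<\mu^+$ has cofinality $\theta$, then $D(a_\delta)\cap\delta$ has a largest element $\gamma(\delta)$. By construction, $\mathrm{tp}(a_\delta/N_\beta)$ does not split over $N_{\gamma(\delta)}$ whenever $\gamma(\delta)<\beta<\delta$.

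By Fodor's lemma and stability, there is a stationary set $E$ of such $\delta$ on which both $\gamma(\delta)=\gamma$ and $\mathrm{tp}(a_\delta/N_{\gamma+1})=p$ are constant. Let $\mathbf p$ be the $N_\gamma$-invariant extension of $p$. By Lemma 2.1,
$$a_\delta\text{ realizes }\mathbf p|N_\beta\qquad\text{whenever }\delta\in E\text{ and }\beta<\delta.\tag{2}$$

Continuity and Lemma 2.1 show that $\mathbf p$ and the resolution $(N_{\gamma+\alpha})_{\alpha<\mu^+}$ satisfy the hypothesis of Lemma 3.3. So $\mathbf p$ is realized by an element $c$ of an extension of $\mathfrak C$. Every small $M\le\mathfrak C$ lies in some $N_\beta$, so by (2), $c$ is an accumulation point. ∎

### 3.3. Symmetry

The last step is classical; compare [BGKV] and [VV].

**Lemma 3.5.** *Suppose $K$ has no order of length $\mu^+$. Let $\mathbf p,\mathbf q$ be $M$-invariant global types on $\mathfrak C$, and let $M\le A,B\le\mathfrak C$ be small. Suppose $a\in A$ realizes $\mathbf p|M$ and $b\in B$ realizes $\mathbf q|A$. Then there is $g\in\mathrm{Aut}(\mathfrak C/M)$ fixing $b$ such that $a$ realizes $\mathbf p|gB$.*

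*Proof.* Call a pair $(x,y)$ *$\mathbf p$-first* if $x$ realizes $\mathbf p|M$ and $y$ realizes $\mathbf q|X$ for some small $X\supseteq M\cup\{x\}$. Call it *$\mathbf q$-first* if $y$ realizes $\mathbf q|M$ and $x$ realizes $\mathbf p|Y$ for some small $Y\supseteq M\cup\{y\}$.

All $\mathbf p$-first pairs have the same type over $M$. Indeed, let $(x,y)$ and $(x',y')$ be such pairs, with witnesses $X$ and $X'$. By invariance we may assume $x=x'$. If $y^*$ realizes $\mathbf q$ over a small model containing $X\cup X'$, then $xy\equiv_M xy^*\equiv_M xy'$. Likewise all $\mathbf q$-first pairs have the same type over $M$.

Choose an increasing chain $(N_\alpha)_{\alpha<\mu^+}$ of small strong submodels of $\mathfrak C$ with $N_0=M$, and $a_\alpha,b_\alpha\in N_{\alpha+1}$ realizing $\mathbf p|N_\alpha$ and $\mathbf q|N_\alpha$ respectively. If $\alpha<\beta<\gamma$, then $(a_\alpha,b_\beta)$ is $\mathbf p$-first and $(a_\gamma,b_\beta)$ is $\mathbf q$-first. As there is no order of length $\mu^+$, the two types coincide.

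Now let $a'$ realize $\mathbf p|B$. Then $(a',b)$ is $\mathbf q$-first and $(a,b)$ is $\mathbf p$-first. So some $g\in\mathrm{Aut}(\mathfrak C/M)$ sends $(a',b)$ to $(a,b)$. By invariance, $a$ realizes $\mathbf p|gB$. ∎

*Proof of Theorem A.* By Propositions 3.4 and 3.2 there is no order of length $\mu^+$.

Let $N,M_0,M,a,b$ be as in Definition 1.1(3). Let $\mathbf p$ be the $N$-invariant extension of $\mathrm{tp}(a/M_0)$, and let $\mathbf q$ be the $M_0$-invariant extension of $\mathrm{tp}(b/M)$. Both are $M_0$-invariant. Take any limit model $B$ over $M_0$ containing $b$, and apply Lemma 3.5 over $M_0$ with $A=M$. Then $M^b=gB$ is a limit model over $M_0$ containing $b$, and $\mathrm{tp}(a/M^b)=\mathbf p|M^b$ does not split over $N$.

The last assertion of the theorem follows from Lemma 2.2. ∎

## 4. Good frames: proof of Theorem C

A good $\mu$-frame [Sh09, II.2.1] consists of sets $S^{bs}(M)$ of nonalgebraic *basic* types and a *nonforking* relation on small models, both invariant under isomorphisms. In this section we assume only the following axioms.

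- $K_\mu$ is nonempty and has amalgamation, joint embedding and no maximal models. Also $|S^{bs}(M)|\le\mu$.
- *Density.* Every proper small extension of $M$ realizes a basic type over $M$.
- *Monotonicity.* If $M\le M'\le N'\le N$ and $p\in S(N)$ does not fork over $M$, then $p|N'$ is basic and does not fork over $M'$.
- *Extension and uniqueness.* If $M\le N$, each basic type over $M$ has exactly one extension to $N$ that does not fork over $M$.
- *Local character and continuity.* Let $(M_i)_{i\le\delta}$ be increasing and continuous, with $\delta<\mu^+$ a limit, and let $p\in S(M_\delta)$. If $p$ is basic, then it does not fork over some $M_i$ with $i<\delta$. If $p|M_i$ does not fork over $M_0$ for every $i<\delta$, then $p$ does not fork over $M_0$.

We must derive the *symmetry axiom*. It says that if $M\le A$, $a\in A$, $\mathrm{tp}(a/M)$ is basic and $\mathrm{tp}(b/A)$ does not fork over $M$, then in some extension of the ambient model there is a small $B\ge M$ containing $b$ such that $\mathrm{tp}(a/B)$ does not fork over $M$.

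The following is a version of [Sh09, II.4.3]. We include the proof to show that symmetry is not used.

**Lemma 4.1.** *If $(M_i)_{i\le\mu}$ is an increasing continuous chain of small models and each $M_{i+1}$ realizes all basic types over $M_i$, then $M_\mu$ is universal over $M_0$.*

*Proof.* Given a small $P_0\ge M_0$, we build increasing continuous sequences of small models $P_i$ and embeddings $f_i:M_i\to P_i$, with $f_0$ the identity. At step $i$ we consider one element $c\in P_i$. By bookkeeping, we arrange that each element of $P_\mu$ is considered at unboundedly many steps. If $\mathrm{tp}(c/f_iM_i)$ is basic, its preimage under $f_i$ is realized in $M_{i+1}$, so we can amalgamate with $c\in f_{i+1}M_{i+1}$. Otherwise we amalgamate arbitrarily.

Suppose $f_\mu$ is not onto. By density, some $c\in P_\mu\setminus f_\mu M_\mu$ has basic type over $f_\mu M_\mu$. By local character and monotonicity, $\mathrm{tp}(c/f_iM_i)$ is basic for all large $i$. So $c$ was put into the range, a contradiction. Thus $f_\mu^{-1}$ embeds $P_0$ into $M_\mu$ over $M_0$. ∎

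*Proof of Theorem C.* By Lemma 4.1 universal extensions exist, so $(H_\mu)$ holds. Let $\mathfrak C$ be saturated and $M\le\mathfrak C$ small. The nonforking extensions of a basic type over $M$ determine an $M$-invariant global type, which we call *basic*. The symmetry axiom is the conclusion of Lemma 3.5 for two basic global types. By Proposition 3.2, it therefore suffices to prove the accumulation property.

By continuity, uniqueness and Lemma 3.3, each basic global type on $\mathfrak C$ is realized in a saturated extension. There are at most $\mu^+$ of these types, since each is determined by a basic type over a member of a fixed resolution. Each extends to a basic global type on any saturated extension of $\mathfrak C$. So in $\mu^+$ steps we obtain one extension of cardinality $\mu^+$ that realizes them all.

Now let $(a_\alpha)_{\alpha<\mu^+}$ be a sequence in $\mathfrak C$. Build an increasing continuous chain $(N^i)_{i\le\mu}$ in $K_{\mu^+}$ with $N^0=\mathfrak C$, such that $N^{i+1}$ realizes all basic global types on some saturated extension of $N^i$. Fix resolutions $(N^i_\alpha)_{\alpha<\mu^+}$. There is a club of limit ordinals $\delta<\mu^+$ with the following two properties.

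(a) $N^i_\delta=N^\mu_\delta\cap N^i$ for all $i\le\mu$.

(b) For all $i<\mu$, $\alpha<\delta$ and $p\in S^{bs}(N^i_\alpha)$, the model $N^{i+1}_\delta$ contains an element that realizes the nonforking extension of $p$ to every $N^i_\beta$ with $\beta\ge\alpha$.

Fix such a $\delta$. By (a), the chain $(N^i_\delta)_{i\le\mu}$ is increasing and continuous. By (b), local character and uniqueness, $N^{i+1}_\delta$ realizes all basic types over $N^i_\delta$. So by Lemma 4.1 there is $c_\delta\in N^\mu_\delta$ with $c_\delta\equiv_{N^0_\delta}a_\delta$.

By Fodor's lemma, $c_\delta$ has a constant value $c$ on a stationary set. This $c$ is an accumulation point of $(a_\alpha)$ over $\mathfrak C$. ∎

## 5. The role of continuity: proof of Theorem D

### 5.1. The countable case

Assume $(H_{\aleph_0})$. Suppose that $(M_n)_{n\le\omega}$ is a universal chain and that $p\in S(M_\omega)$ splits over every $M_n$ with $n<\omega$.

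If $B$ is universal over $A$, then there is $A'$ universal over $A$ with $B$ universal over $A'$. To see this, embed two successive universal extensions of $A$ into $B$ over $A$. Hence there are countable models $N_q$, for $q\in\mathbb Q\cap[0,1]$, such that $N_0=M_0$ and $N_{q'}$ is universal over $N_q$ whenever $q<q'$.

For real $r\in(0,1)$ put $N_{<r}=\bigcup_{q<r}N_q$. The back-and-forth between two universal $\omega$-chains gives an isomorphism $f_r:M_\omega\to N_{<r}$ such that each $N_q$ with $q<r$ lies in some $f_r(M_n)$. By monotonicity, $f_r(p)$ splits over $N_q$ for every $q<r$.

Realize $f_r(p)$ by some $c_r\in N_1$. Since $N_1$ is countable, one element $c$ equals $c_r$ for uncountably many $r$. Every uncountable set of reals contains a strictly increasing sequence, so we find $r_0<r_1<\cdots$ with $c_{r_k}=c$ for all $k$. Then $\mathrm{tp}(c/N_{<r_{k+1}})$ splits over $N_{<r_k}$ for every $k$. This contradicts Lemma 2.3 and proves (1). ∎

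### 5.2. A long line for each uncountable cardinal

Let $\mu$ be uncountable. Order $L={}^\omega\mu$ and $L_\alpha=\alpha\times L$ lexicographically, and put $\Lambda=L_{\mu^+}$. Every nonempty subset of $\Lambda$ has an infimum, obtained by minimizing the coordinates one after another.

**(a)** *$L_{\alpha+1}\cong L$ for every $\alpha<\mu^+$.*

Clearly $L\cong L_\mu$. So for $\alpha<\mu$ we have $L_{\alpha+1}\cong L_{\alpha+\mu}=L_\mu\cong L$. Also $L_{\mu+1}\cong L_2\cong L$. Now use induction on $\alpha$. The successor step follows from $L_2\cong L$. A limit ordinal $\delta$ can be cut into $\mathrm{cf}(\delta)$ consecutive intervals, each with a last element. By induction $L_\delta\cong L_{\mathrm{cf}(\delta)}$, so $L_{\delta+1}\cong L_{\mathrm{cf}(\delta)+1}\cong L$.

**(b)** *If $x<y$ in $\Lambda$, then $[x,\infty)\cong\Lambda$, and $[x,y)$ has an initial segment isomorphic to $L$.*

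Write $x=(\alpha,\eta)$. Let $B_n$ be the set of $(\alpha,\nu)$ with $\nu|n=\eta|n$ and $\nu(n)>\eta(n)$. Then $B_n\cong L$. The set
$$I_n=\{x\}+\cdots+B_{n+1}+B_n$$
is an initial segment of $[x,\infty)$ whose order type depends on neither $x$ nor $n$. Taking $x=\min\Lambda$ and $n=0$ shows that $I_n\cong L$. Both assertions follow, since $I_0$ is a final segment of $\{\alpha\}\times L$ and $\bigcap_n I_n=\{x\}$.

Let $C$ be the set of $x\in\Lambda$ such that $(-\infty,x)$ has cofinality $\omega_1$. A point with infinitely many nonzero coordinates is the supremum of its truncations, so it is not in $C$. Hence bounded subsets of $C$ have cardinality at most $\mu$. By (a) and (b), each interval $[x,y)$ begins with a copy of $L_{\omega_1\cdot\mu+1}$, so it contains $\mu$ points of $C$. In particular $|C|=\mu^+$.

Using infima, we see that the proper nonempty initial segments of $C$ without a last element are exactly the sets $C_x=C\cap(-\infty,x)$ with $x>\min\Lambda$. Each has cardinality $\mu$.

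**(c)** *Every isomorphism $C_x\to C_y$ extends to an automorphism of $C$.*

By (b), $C\cap(x,\infty)\cong C$. Moreover, $x\in C$ if and only if $C_x$ has cofinality $\omega_1$. So the order type of $C_x$ determines the order type of $C\setminus C_x$.

**(d)** *If $x<y$ and $x<z$, then $C_z$ embeds over $C_x$ onto an initial segment of $C_y$.*

By (b), $[x,z)$ is isomorphic to a bounded initial segment of $\Lambda$. By (a) it is then isomorphic to an initial segment of $L$, and by (b) to an initial segment of $[x,y)$. This isomorphism fixes $x$, and it preserves membership in $C$.

Let $K$ be the class of linear orders isomorphic to $C$ or to some $C_x$. Let $M\le N$ mean that $M$ is an initial segment of $N$. By (c), if $M\le N$, then every isomorphism of $M$ onto an initial segment of $C$ extends to one of $N$. This gives amalgamation. By induction on the length of a chain, it also shows that the union of a chain in $K$ is isomorphic to an initial segment of $C$, and so belongs to $K$. The other AEC axioms are immediate, with $\mathrm{LS}(K)=\mu$.

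The class $K_\mu$ has joint embedding and no maximal models. By (d), every proper small extension of a small model is universal over it, so $(H_\mu)$ holds. Up to isomorphism, $C$ is the only model of cardinality greater than $\mu$. An increasing $\mu^+$-sequence in $C$ gives an order of length $\mu^+$. A $(\mu,\delta)$-limit model has cofinality $\mathrm{cf}(\delta)$ as a linear order, so its isomorphism type determines $\mathrm{cf}(\delta)$.

It remains to check local character. If $c,c'\in C$ are greater than $x$, then by (d) both $C_c$ and $C_{c'}$ are $(\mu,\omega_1)$-limit models over $C_x$. So they are isomorphic over $C_x$, and (c) gives $c\equiv_{C_x}c'$. Thus over each small $M$ there is a single type $p_M$ of elements that lie above $M$ and are not the least such element. The family $(p_M)$ is preserved by isomorphisms and restrictions, so $p_M$ splits over no submodel. If $M$ does not have cofinality $\omega_1$, then $p_M$ is the only nonalgebraic type over $M$. An algebraic type does not split over a model containing its realization. This proves local character at every regular $\theta\ne\aleph_1$, and completes the proof of (2). ∎

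## 6. Grossberg's question: proof of Theorem E

This section is independent of the previous ones. We construct a class in which every strong extension is built in well-ordered layers. The layers cannot be seen in a single countable model, but they can be recovered from a pair $M\le N$.

All structures in this section have one ternary relation $R$. A countable structure $M$ is *random* if, for every finite $A\subseteq M$, every one-point extension of $A$ embeds into $M$ over $A$. Random structures are infinite, any two are isomorphic, and the union of a countable chain of them is random.

### 6.1. One layer

The following extension is in the spirit of Katětov's construction of the Urysohn space.

Let $M$ be a countable substructure of $N$. A triple $(z,x,y)\in N^3\setminus M^3$ is *exceptional over $M$* if it violates the rule
$$R(z,x,y)\iff x\in M\text{ and }y\notin M.\tag{3}$$
Say that $N$ is *thin over $M$* if, for every finite $F\subseteq N$, the substructure $M\cup F$ contains only finitely many exceptional triples. Write $M\lhd N$ if

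- $N$ is countable and thin over $M$, and
- for every finite $F\subseteq N$, every one-point extension of $M\cup F$ that is thin over $M$ embeds into $N$ over $M\cup F$.

**Lemma 6.1.** *Let $M$ be countable.*

1. *There is $N$ with $M\lhd N$.*
2. *If $M\lhd N$, then $N$ is random and $N\ne M$.*
3. *If $M\lhd N$ and $M'\lhd N'$, every isomorphism $M\to M'$ extends to an isomorphism $N\to N'$.*

*Proof.* (1) A thin one-point extension of $M\cup F$ is determined by the finite set of exceptional triples involving the new point. So there are only countably many. Any one of them can be added to any thin $N'\supseteq M\cup F$, by deciding all other new triples according to (3). The result is still thin. Starting from $M$, we meet all requirements in $\omega$ steps.

(2) Let $A\cup\{w\}$ be a one-point extension of a finite $A\subseteq N$. Extend it to a one-point extension of $M\cup A$ by deciding the remaining triples involving $w$ according to (3). This extension is thin over $M$, so it embeds into $N$ over $M\cup A$.

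(3) Go back and forth through the isomorphisms $M\cup F\to M'\cup F'$, with $F$ and $F'$ finite, that extend the given one. ∎

### 6.2. The class

A *path* from $M$ to $N$ is a continuous chain $(M_\alpha)_{\alpha\le\delta}$ with $\delta\le\omega_1$ such that $M_0=M$ is random, $M_\delta=N$, and $M_\alpha\lhd M_{\alpha+1}$ for all $\alpha<\delta$. By Lemma 6.1(2), a path is strictly increasing, and $M_\alpha$ is random for every countable $\alpha$. In particular, the segment of a path between two distinct indices is again a path.

Let $K$ be the class of last terms of paths. For $M,N\in K$, put $M\le N$ if $M=N$ or there is a path from $M$ to $N$.

Given a path, the *rank* of $x\in N$ is $\rho(x)=\min\{\alpha: x\in M_\alpha\}$. By continuity it is $0$ or a successor ordinal.

**Lemma 6.2.** *Let $\rho$ be the rank of a path from $M$ to $N$, and let $x,y\in N$ not both lie in $M$. Then for all but finitely many $z\in M$,*
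$$R(z,x,y)\iff\rho(x)<\rho(y).$$

*Proof.* Write $\max(\rho(x),\rho(y))=\alpha+1$. As $M_{\alpha+1}$ is thin over $M_\alpha$, only finitely many triples $(z,x,y)$ with $z\in M$ are exceptional over $M_\alpha$. For the others, $R(z,x,y)$ holds if and only if $x\in M_\alpha$ and $y\notin M_\alpha$. This is equivalent to $\rho(x)<\rho(y)$. ∎

**Lemma 6.3.** *Let $(M_\alpha)_{\alpha\le\delta}$ be a path from $M$ to $N$. Its terms are exactly the structures $M'$ with $M\subseteq M'\le N$. In particular, there is only one path from $M$ to $N$.*

*Proof.* Every term has this property. Conversely, suppose $M\subseteq M'\le N$. We may assume $M'\ne N$. Let $x\in M'$ and $y\in N\setminus M'$. By Lemma 6.2 for a path from $M'$ to $N$, we have $R(z,x,y)$ for all but finitely many $z\in M'$, and hence for all but finitely many $z\in M$. Since $M$ is infinite, Lemma 6.2 for the given path yields $\rho(x)<\rho(y)$.

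Let $\beta+1$ be the least rank of an element of $N\setminus M'$. Then $M_\beta\subseteq M'$ by minimality, and $M'\subseteq M_\beta$ by the inequality just proved. ∎

*Proof of Theorem E.* We first check the AEC axioms.

*Order and invariance.* Both $K$ and $\le$ are invariant under isomorphisms, and $\le$ refines the substructure relation. If $M<N<P$, then $N$ is countable. So the path from $M$ to $N$ has countable length, and it can be concatenated with the path from $N$ to $P$. Thus $\le$ is a partial order.

*Coherence.* Suppose $M\subseteq M'$ and $M,M'\le N$. If $M=N$, there is nothing to prove. Otherwise $M'$ lies on the path from $M$ to $N$ by Lemma 6.3, so $M\le M'$.

*Unions of chains.* Let $(N_i)_{i<\gamma}$ be a $\le$-increasing chain with no largest term, and let $N$ be its union. Each $N_i$ is countable. By Lemma 6.3, the paths from $N_0$ to the $N_i$ are initial segments of one another. Their lengths are countable, so the supremum of these lengths is a limit ordinal $\delta\le\omega_1$. The union of these paths, with $N$ placed at position $\delta$, is a path through all the $N_i$. Hence $N\in K$ and $N_i\le N$ for all $i$.

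*Smoothness.* Suppose also that $N_i\le P$ for all $i$. By Lemma 6.3, every $N_i$ lies on the path from $N_0$ to $P$. That path is continuous, so $N$ lies on it too. Hence $N\le P$.

*Löwenheim–Skolem.* An uncountable $N\in K$ ends a path of length $\omega_1$. So it has cardinality $\aleph_1$, and each countable subset lies in a countable term of the path. Thus $\mathrm{LS}(K)=\aleph_0$, and $K$ has no model of cardinality $\aleph_2$.

By Lemma 6.1(1), paths of length $\omega_1$ exist. By Lemma 6.1(3) and induction, an isomorphism between the first terms of two paths of equal length extends to an isomorphism between their last terms. This gives categoricity in $\aleph_1$. It also gives amalgamation: of two paths starting at $M$, the shorter is isomorphic over $M$ to an initial segment of the longer. Finally, the countable members of $K$ are the random structures, so $K$ is categorical in $\aleph_0$. ∎

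The rank of $x$ is an invariant of $\mathrm{tp}(x/M)$, so this class is not stable in $\aleph_0$. This agrees with Theorem D(1) and [MVY]. By Lemma 6.2, the relation $\le$ on countable models is defined by Borel conditions together with the well-foundedness of one relation. So it is coanalytic, whereas in Shelah's theorem for $\mathrm{PC}_{\aleph_0}$ classes it is analytic.

## 7. What remains open

The conjecture recorded in [Van16] is that uniqueness of limit models is *equivalent* to superstability. Corollary B proves in full that superstability implies uniqueness. The converse holds for $\mu=\aleph_0$ by Theorem D(1), and it is known for tame classes in sufficiently large cardinals [GV]. We do not settle it in general.

Theorem E refutes Grossberg's question at $\lambda=\aleph_0$. We do not know whether there is a counterexample with $\lambda$ uncountable. For $\mu=\aleph_1$, the class of Section 5.2 comes close: it has exactly two models of cardinality $\aleph_1$, one of cardinality $\aleph_2$, and none of cardinality $\aleph_3$.

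## References

[Bea] J. Beard, *Long limit models are isomorphic assuming a splitting-like relation*, arXiv:2511.18665.

[BM] J. Beard and M. Mazari-Armida, *On the spectrum of limit models*, arXiv:2503.11605.

[BGKV] W. Boney, R. Grossberg, A. Kolesnikov and S. Vasey, *Canonical forking in AECs*, Ann. Pure Appl. Logic 167 (2016), 590–613.

[BV] W. Boney and M. VanDieren, *Limit models in strictly stable abstract elementary classes*, Math. Log. Q. 70 (2024); arXiv:1508.04717.

[GVV] R. Grossberg, M. VanDieren and A. Villaveces, *Uniqueness of limit models in classes with amalgamation*, Math. Log. Q. 62 (2016), 367–382.

[GV] R. Grossberg and S. Vasey, *Equivalent definitions of superstability in tame abstract elementary classes*, J. Symb. Log. 82 (2017), 1387–1408.

[MVY] M. Mazari-Armida, S. Vasey and W. Yang, *On stability and existence of models in abstract elementary classes*, arXiv:2406.15263.

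[MY] M. Mazari-Armida and W. Yang, *Building models in small cardinals in local abstract elementary classes*, arXiv:2310.14474.

[Sh99] S. Shelah, *Categoricity for abstract classes with amalgamation*, Ann. Pure Appl. Logic 98 (1999), 261–294.

[Sh01] S. Shelah, *Categoricity of an abstract elementary class in two successive cardinals*, Israel J. Math. 126 (2001), 29–128.

[Sh09] S. Shelah, *Classification Theory for Abstract Elementary Classes*, College Publications, 2009.

[ShVa] S. Shelah and S. Vasey, *Abstract elementary classes stable in $\aleph_0$*, Ann. Pure Appl. Logic 169 (2018), 565–587.

[ShVi] S. Shelah and A. Villaveces, *Toward categoricity for classes with no maximal models*, Ann. Pure Appl. Logic 97 (1999), 1–25.

[Van06] M. VanDieren, *Categoricity in abstract elementary classes with no maximal models*, Ann. Pure Appl. Logic 141 (2006), 108–147.

[Van16] M. VanDieren, *Superstability and symmetry*, Ann. Pure Appl. Logic 167 (2016), 1171–1183; arXiv:1507.01990.

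[VV] M. VanDieren and S. Vasey, *Symmetry in abstract elementary classes with amalgamation*, Arch. Math. Logic 56 (2017), 423–452.

[Vas17] S. Vasey, *Saturation and solvability in abstract elementary classes with amalgamation*, Arch. Math. Logic 56 (2017), 671–690.

[Vas19a] S. Vasey, *The categoricity spectrum of large abstract elementary classes*, Selecta Math. 25 (2019); arXiv:1805.04068.

[Vas19b] S. Vasey, *Accessible categories, set theory, and model theory: an invitation*, arXiv:1904.11307.
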